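\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\code}{\mathrm{code}}

\title{Freeness problems in integer matrix groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that no algorithm decides whether finitely many given matrices in $\SL_6(\Z)$ generate a free group. Starting from a reversible counter machine, we construct fixed matrices $h_1,\ldots,h_d$ and one more matrix $c_m$, whose entries are polynomials in an integer $m$ coding the input. If the machine halts on this input, the group generated by these matrices contains $\Z^2$. If it does not halt, the matrices are a free basis. In a larger fixed dimension, freeness is undecidable already for two matrices. We also obtain undecidability of freeness for subgroups of the right-angled Artin group of the pentagon, of braid groups on at least four strands, of $\Aut(F_n)$ for $n\geq2$, and of all mapping class groups of complexity at least two.
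\end{abstract}

\section{Introduction}

The freeness problem asks whether finitely many given elements of a group generate a free group. For matrix groups it is an old question. By the Tits alternative \cite{Tits}, a finitely generated linear group is virtually solvable or contains a nonabelian free group, but deciding whether particular matrices satisfy a relation is difficult even for two parabolic $2\times2$ matrices \cite{LyndonUllman}. See \cite{DetinkoFlannery} for a survey of algorithmic problems on linear groups.

For \emph{semigroups} of $3\times3$ integer matrices, freeness was proved undecidable by Klarner, Birget and Satterfield \cite{KBS}. Their matrices are triangular, so the groups they generate are solvable. For groups, the classical source of undecidability is Mihailova's subgroup of $F_2\times F_2\leq\SL_4(\Z)$ \cite{Mihailova}, but freeness is decidable inside $F_2\times F_2$ (Remark~\ref{rem:product}). As far as we know, the freeness problem for groups of integer matrices has been open in every dimension greater than two. Here we show that it is undecidable from dimension six on.

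Several neighboring problems were settled recently. Breuillard and Kocharyan \cite{BK} proved that the stabilizer problem for matrix groups is undecidable. Carvalho \cite{Carvalho} proved that the Post correspondence problem for free groups is undecidable, and deduced that the stabilizer problem is undecidable for subgroups of $\SL_4(\Z)$ that are promised to be free. Torsion-freeness of matrix groups is studied by Dong and Rauzy \cite{DongRauzy}. Closest to our work is a theorem of Kazachkov \cite{Kazachkov}: the right-angled Artin group of a cycle of length at least five contains a finitely generated free subgroup with undecidable membership problem. He also derives consequences for mapping class groups. We work in some of the same ambient groups, but study a different problem and do not use his results.

Our starting point is the reduction by which Salo \cite{Salo} proved that topological conjugacy is undecidable in the Brin--Thompson groups. Following Kari and Ollinger \cite{KaOl08}, he completes a reversible machine by an arrow of time, so that halting becomes periodicity, and then arranges that periodicity produces an identity in a group. We use the same completion and turn a periodic orbit into a commutation relation. Counter machines were simulated in right-angled Artin groups by Lohrey and Steinberg \cite{LohreySteinberg}, for rational subsets and submonoids. In a subgroup every instruction can also be run backward, and reversibility is what lets us control the additional computations.

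\subsection{Freeness relations and the main result}

Let $G$ be a group. We consider three sets of finite tuples $\bar g$ of elements of $G$:
\begin{align*}
\Fr_1(G)&=\{\bar g:\bar g\text{ is a free basis of }\langle\bar g\rangle\},\\
\Fr_2(G)&=\{\bar g:\langle\bar g\rangle\text{ is a free group}\},\\
\Fr_3(G)&=\{\bar g:\langle\bar g\rangle\text{ has no subgroup isomorphic to }\Z^2\}.
\end{align*}
The first two are the usual versions of the freeness problem. Clearly $\Fr_1(G)\subseteq\Fr_2(G)\subseteq\Fr_3(G)$. Elements are given as matrices, or as words in a fixed finite generating set.

Given groups $A,B,C,X,Y$, their \emph{pentagon product} is the quotient $\Pi$ of their free product by the relations
\[
 [X,B]=[B,A]=[A,Y]=[Y,C]=[C,X]=1.
\]
A \emph{marking} of $\Pi$ consists of elements $a\in A$, $b\in B$, $c\in C$ of infinite order and nontrivial elements $x\in X$, $y\in Y$. When all five groups are infinite cyclic, $\Pi$ is the right-angled Artin group $A(C_5)$ of the pentagon. For matrices we will take $x$ and $y$ to be involutions, which lowers the dimension.

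\begin{theorem}\label{thm:main}
Let $\Pi$ be a marked pentagon product. There are elements $h_1,\ldots,h_d\in\Pi$ and a $\Sigma^0_1$-complete set $S$ of positive integers with the following property. For $m\geq1$, put $c_m=a^{-m}ca^m$ and $G_m=\langle h_1,\ldots,h_d,c_m\rangle$.
\begin{enumerate}
\item If $m\in S$, then $G_m$ has the presentation $\langle h_1,\ldots,h_d,c_m\mid[w,c_m]=1\rangle$ for some nonempty reduced word $w$ in the $h_i$. In particular, $G_m$ contains $\Z^2$.
\item If $m\notin S$, then $h_1,\ldots,h_d,c_m$ is a free basis of $G_m$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:intro}
The sets $\Fr_i(G)$, $1\leq i\leq3$, are undecidable, and $\Fr_1(G)$ is $\Pi^0_1$-complete, for each of the following groups $G$:
\begin{enumerate}
\item $\SL_n(\Z)$ for $n\geq6$;
\item $A(C_5)$, the braid group $B_n$ for $n\geq4$, $\Aut(F_n)$ for $n\geq2$, and $\Out(F_n)$ for $n\geq3$;
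\item the mapping class group of an orientable surface of genus $g$ with $p$ punctures, whenever $3g-3+p\geq2$.
\end{enumerate}
Moreover, there is an $N$ for which it is undecidable whether two given matrices in $\SL_N(\Z)$ generate a free group.
\end{corollary}

In the matrix statements, all matrices but one are fixed, and the entries of the last one are polynomials in $m$. We do not settle the problem in dimensions $3$, $4$ and $5$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pentagon products and amalgams}

We use standard facts on amalgams and their Bass--Serre trees \cite{Serre}. Fix a marked pentagon product $\Pi$, and put
\[
 D=A\times B,\qquad P=(X\times B)*_BD*_A(A\times Y),\qquad\Theta=\langle X,Y\rangle\leq P.
\]
Comparing presentations gives
\begin{equation}\label{eq:split}
 \Pi=P*_\Theta(\Theta\times C).
\end{equation}

A \emph{lock} is a nontrivial element $t$ of $X$ or of $Y$. Put $D_t=B$ if $t\in X$, and $D_t=A$ if $t\in Y$, so that $t$ commutes with $D_t$. Consider a word
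\begin{equation}\label{eq:word}
 z_0t_1z_1\cdots t_nz_n,\qquad z_j\in D,\quad t_j\text{ locks}.
\end{equation}
We call it \emph{taut} if $z_j\notin D_{t_j}$ whenever $1\leq j<n$ and $t_j,t_{j+1}$ both belong to $X$ or both belong to $Y$.

\begin{lemma}\label{lem:taut}
Let $g\in P$ be represented by a taut word \eqref{eq:word} with $n\geq1$. Then $g\notin D$, and if $g\in\Theta$, then $z_0\in D_{t_1}$. Also $\Theta\cap D=1$.
\end{lemma}

\begin{proof}
In the Bass--Serre tree of $P$, let $o$ be the vertex given by the coset $D$. For a lock $t$, let $o_t$ be the adjacent vertex $X\times B$ or $A\times Y$, according to the factor containing $t$. Then $t$ fixes $o_t$ and moves $o$, and the stabilizer of $o_t$ in $D$ is $D_t$. The word defines a path
\[
 o,\quad z_0o_{t_1},\quad z_0t_1o,\quad z_0t_1z_1o_{t_2},\quad\ldots,\quad go.
\]
It does not backtrack at a translate of $o_{t_j}$, because $t_jo\neq o$. It backtracks at the following translate of $o$ only if $o_{t_j}=z_jo_{t_{j+1}}$, which tautness excludes. So the path is a geodesic of length $2n$, and $g\notin D$.

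A nontrivial element of $\Theta$ is an alternating product of locks from $X$ and $Y$. This is a taut word with all $z_j=1$. Hence $\Theta\cap D=1$, and for such an element the geodesic starts with the edge from $o$ to $o_x$ or to $o_y$. If $g\in\Theta$, uniqueness of geodesics gives $z_0o_{t_1}\in\{o_x,o_y\}$. These two vertices lie in different orbits, so $z_0o_{t_1}=o_{t_1}$ and $z_0\in D_{t_1}$.
\end{proof}

\begin{lemma}\label{lem:amalgam}
Let $K\leq P$ and $I=K\cap\Theta$. The natural map $K*_I(I\times\langle c\rangle)\to\Pi$ is injective, and its image is $\langle K,c\rangle$.
\end{lemma}

\begin{proof}
The subgroups $K\leq P$ and $I\times\langle c\rangle\leq\Theta\times C$ both meet $\Theta$ exactly in $I$. Therefore a reduced alternating word in their amalgam is also reduced in \eqref{eq:split}. The claim follows from the normal form theorem.
\end{proof}

\subsection{Reflection representations}

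Let $\beta=(\beta_{ij})$ be a symmetric $r\times r$ integer matrix with $\beta_{ii}=1$ and $\beta_{ij}\leq0$ for $i\neq j$. We regard it as a bilinear form on $\Z^r$, with standard basis $\mathbf e_1,\ldots,\mathbf e_r$. Let $W$ be the right-angled Coxeter group generated by involutions $s_1,\ldots,s_r$, where $s_i$ and $s_j$ are required to commute when $\beta_{ij}=0$.

\begin{theorem}[Tits, Vinberg \cite{Vinberg}; see {\cite[Sections 3.7--3.13]{Kac}}]\label{thm:tits}
The formula $s_i(v)=v-2\beta(\mathbf e_i,v)\mathbf e_i$ defines a faithful action of $W$ on $\Z^r$. For every $w\in W$ and every $i$, the coordinates of $w\mathbf e_i$ are all nonnegative or all nonpositive.
\end{theorem}

In the language of \cite{Kac}, $W$ is the Weyl group of the generalized Cartan matrix $2\beta$, acting on the root lattice.

\section{Overview}

The construction passes through the following objects.
\begin{center}
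\begin{tikzpicture}
\node (M) at (0,0) {$M$};
\node (Mh) at (1.8,0) {$\widehat M$};
\node (Ga) at (3.6,0) {$\Gamma$};
\node (H) at (5.4,0) {$H$};
\node (G) at (7.2,0) {$G_m$};
\node (SL) at (9.4,0) {$\SL_6(\Z)$};
\draw (M) edge[->] (Mh);
\draw (Mh) edge[->] (Ga);
\draw (Ga) edge[->] (H);
\draw (H) edge[->] (G);
\draw (G) edge[->] (SL);
\end{tikzpicture}
\end{center}
Here $M$ is a reversible counter machine with undecidable halting problem, and $\widehat M$ is its completion by an arrow of time. An initial configuration is periodic for $\widehat M$ exactly when $M$ halts on it. These machines are described in Section~\ref{sec:machines}.

In Section~\ref{sec:encoding} we encode $\widehat M$ in a finite graph $\Gamma$ whose edges are labeled by elements of $P$. The closed paths of $\Gamma$ form a free subgroup $H\leq P$. All counters are stored in one integer, which is passed back and forth between the exponents of $a$ and $b$. A power of $b$ can be moved across $x$, but a nontrivial power of $a$ cannot. Thus $x$ tests that the exponent of $a$ is zero, and $y$ does the same for $b$.

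In Section~\ref{sec:obstruction} we show that all letters $a$ and $b$ cancel in a nontrivial element of $a^mHa^{-m}$ exactly when it describes a periodic computation with initial value $m$. What remains lies in $\Theta$, so it commutes with $c$. Detecting a subgroup by a letter that centralizes it is a classical device from the word problem. The matrices are constructed in Section~\ref{sec:consequences}.

\section{The counter machines used in the reduction}\label{sec:machines}

A \emph{counter machine} with $k$ counters has a finite set $Q$ of states and finitely many instructions $(q,i,\omega,q')$, where $q,q'\in Q$, $1\leq i\leq k$ and $\omega\in\{+,-,0,\mathsf Z,\mathsf P\}$. Its configurations are the pairs $(q,\bar n)\in Q\times\N^k$. The instruction $(q,i,\omega,q')$ changes the state from its \emph{source} $q$ to its \emph{target} $q'$, and acts on the counters as follows.
\begin{itemize}
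\item The operation $+$ adds one to $n_i$, and the operation $0$ changes nothing.
\item The operation $-$ applies only when $n_i>0$, and subtracts one from $n_i$.
\item The \emph{tests} $\mathsf Z$ and $\mathsf P$ change nothing, and apply only when $n_i=0$ and $n_i>0$, respectively.
\end{itemize}
The machine is \emph{reversible} if any two distinct instructions with a common source, or with a common target, are a $\mathsf Z$-test and a $\mathsf P$-test on the same counter. In particular, each configuration then has at most one successor.

\begin{theorem}[Minsky \cite{Minsky}, Morita \cite{Morita}]\label{thm:morita}
There is a reversible counter machine $M$ with distinct states $q_0,q_f$ such that
\[
 L=\{\bar n:\text{the computation from }(q_0,\bar n)\text{ reaches the state }q_f\}
\]
is $\Sigma^0_1$-complete.
\end{theorem}

Minsky's theorem gives a deterministic machine with this property, and Morita simulates any deterministic machine by a reversible one with two more counters, initially zero.

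We may assume that no instruction leaves $q_f$, by deleting any that do. We may also assume that no instruction enters the initial state. To arrange this, add a counter $k+1$ and states $q_s,q',q''$, redirect to $q'$ all instructions that entered $q_0$, and add
\[
 (q',k+1,+,q''),\qquad(q'',k+1,\mathsf P,q_0),\qquad(q_s,k+1,\mathsf Z,q_0).
\]
The new machine is reversible. Started in $q_s$ with the new counter at zero, it simulates the old one. We rename $q_s$ as $q_0$ and keep the notation $M$, $k$, $L$.

We next complete $M$ as in \cite{KaOl08,Salo}. Let $\omega\mapsto\bar\omega$ exchange $+$ and $-$ and fix the other three symbols. The machine $\widehat M$ has states $Q\times\{0,1\}$, and the second coordinate is the \emph{arrow of time}. Each instruction $(q,i,\omega,q')$ of $M$ gives two instructions
\[
 \bigl((q,0),i,\omega,(q',0)\bigr),\qquad\bigl((q',1),i,\bar\omega,(q,1)\bigr).
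\]
Two further instructions turn the arrow:
\[
 \bigl((q_f,0),1,0,(q_f,1)\bigr),\qquad\bigl((q_0,1),1,0,(q_0,0)\bigr).
\]
By our assumptions on $q_0$ and $q_f$, neither of these shares its source or its target with another instruction. Hence $\widehat M$ is reversible. Put $q_*=(q_0,0)$. A configuration is \emph{periodic} if the computation from it returns to it after a positive number of steps.

\begin{lemma}\label{lem:arrow}
The configuration $(q_*,\bar n)$ is periodic for $\widehat M$ if and only if $\bar n\in L$.
\end{lemma}

\begin{proof}
If $\bar n\in L$, then $\widehat M$ follows $M$ until it reaches $(q_f,0)$ and turns the arrow. It then undoes the same steps, arrives at $((q_0,1),\bar n)$, and turns the arrow again. Conversely, the state $q_*$ can be entered only from $(q_0,1)$, and the arrow changes from $0$ to $1$ only at $(q_f,0)$. So a computation that returns to $q_*$ has passed through $(q_f,0)$.
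\end{proof}

\section{Encoding and the free subgroup}\label{sec:encoding}

\subsection{Work cycles and links}

Choose distinct primes $p_1,\ldots,p_k$ and put $\code(\bar n)=\prod_ip_i^{n_i}$. Counter operations become multiplication, division and divisibility tests, as in \cite{Minsky,Morita} and in the modular machines of \cite{AanderaaCohen}.

We encode $\widehat M$ by finitely many disjoint directed cycles, called \emph{work cycles}, together with directed \emph{links} between their vertices. A work cycle may be a single loop. Each edge of a work cycle has a label $a^{-r}b^s$ with $r,s\geq1$. We say that it \emph{reads} $r$ and \emph{writes} $s$.

A \emph{position} is a pair $(e,m)$, where $e$ is a link and $m\geq1$. To find its successor, start at the head of $e$ and walk forward around the work cycle. Suppose that at some vertex the total amount read is exactly $m$, and that a link $e'$ starts at this vertex. Then the successor is $(e',m')$, where $m'$ is the total amount written. Otherwise there is no successor.

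For each state $q$ of $\widehat M$ we take a link $e_q$. Its ends, the work cycles and the other links are specified as follows.
\begin{enumerate}
\item For an instruction $(q,i,\omega,q')$ with $\omega$ equal to $+$, $-$ or $0$, take a loop labeled $a^{-1}b^{p_i}$, $a^{-p_i}b$ or $a^{-1}b$, respectively. Its vertex is the head of $e_q$ and the tail of $e_{q'}$.
\item If $q$ is the source of a test on counter $i$, take a cycle $O_q$ with vertex set $\Z/p_i\Z$ and edges $j\to j+1$ labeled $a^{-1}b$. Its vertex $0$ is the head of $e_q$. If $q'$ is the target of a test on counter $i$, take another such cycle $O'_{q'}$, whose vertex $0$ is the tail of $e_{q'}$.
\item For a test $(q,i,\mathsf P,q')$, add a link from $0\in O_q$ to $0\in O'_{q'}$. For a test $(q,i,\mathsf Z,q')$, add a link from $j\in O_q$ to $-j\in O'_{q'}$ for every nonzero residue $j$.
\item Each end of a link $e_q$ that is still unspecified is placed at a new vertex, carrying a loop labeled $a^{-1}b$.
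\end{enumerate}
Since $\widehat M$ is reversible, no end of a link is specified twice, and
\begin{equation}\label{eq:links}
 \text{each vertex is the tail of at most one link and the head of at most one link.}
\end{equation}
In particular, successors are unique. Put $e_*=e_{q_*}$ and
\[
 S=\{m\geq1:\text{the position }(e_*,m)\text{ is periodic}\}.
\]

\begin{lemma}\label{lem:simulation}
We have $\code(\bar n)\in S$ if and only if $\bar n\in L$. Hence $S$ is $\Sigma^0_1$-complete.
\end{lemma}

\begin{proof}
Represent a configuration $(q,\bar n)$ by the position $(e_q,m)$ with $m=\code(\bar n)$. If the instruction at $q$ is $(q,i,\omega,q')$ with $\omega$ equal to $+$, $0$ or $-$, the successor is $(e_{q'},p_im)$, $(e_{q'},m)$ or $(e_{q'},m/p_i)$, respectively. In the last case it exists exactly when $p_i\mid m$, that is, when $n_i>0$.

If $q$ is the source of tests on counter $i$, the walk in $O_q$ ends at the residue of $m$, having written $m$. A link starts there exactly when one of the tests applies. If this test has target $q'$, the link leads to the residue of $-m$ in $O'_{q'}$. The next walk then ends at $0$, and we reach $(e_{q'},m)$. If no instruction leaves $q$, the position has no successor.

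So each step of $\widehat M$ is simulated by one or two steps on positions, and the intermediate positions do not involve the links $e_q$. The first claim now follows from Lemma~\ref{lem:arrow}. Since $S$ is recursively enumerable and $\code$ is computable, so does the second.
\end{proof}

\subsection{The subgroup of closed paths}

Subdivide each link into two directed edges, and label the first by $x$ and the second by $y$. At the new middle vertex attach a loop labeled $a^{-1}b$, called a \emph{return loop}. Let $v$ be the head of $e_*$, and let $\Gamma$ be the connected component of $v$ in the resulting labeled graph.

By a \emph{transfer cycle} we mean a work cycle or a return loop. We will use three properties of $\Gamma$.
\begin{enumerate}
\item[(T1)] Every vertex lies on exactly one transfer cycle. Along the orientation of this cycle, each edge has a negative exponent of $a$ and a positive exponent of $b$.
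\item[(T2)] Every $x$-edge goes from a work cycle to a return loop, and every $y$-edge goes from a return loop to a work cycle.
\item[(T3)] Every vertex is incident with at most one $x$-edge and at most one $y$-edge.
\end{enumerate}
The last property follows from \eqref{eq:links}.

Paths may traverse edges backward, in which case the label is inverted. A path is \emph{reduced} if no edge is immediately followed by its reverse. Multiplying labels defines a homomorphism $\lambda:\pi_1(\Gamma,v)\to P$. Let $H$ be its image.

The label of a path has the form \eqref{eq:word}, where the locks $t_j\in\{x^{\pm1},y^{\pm1}\}$ come from the $x$-edges and $y$-edges, and $z_j\in\langle a,b\rangle\cong\Z^2$ is the label of a path in a transfer cycle.

\begin{lemma}\label{lem:free}
The label of every reduced path is taut, and $\lambda$ is injective.
\end{lemma}

\begin{proof}
A nonempty reduced path in a transfer cycle never changes direction. By (T1), both exponents in its label are nonzero. Since $a$ and $b$ have infinite order, this label lies in neither $A$ nor $B$.

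Suppose that the consecutive locks $t_j,t_{j+1}$ of a reduced path both come from $x$-edges. If the path between them were empty, then by (T2) and (T3) the second edge would be the reverse of the first. So this path is nonempty, and $z_j\notin B$. The same argument applies to two $y$-edges. This proves tautness.

A nonempty reduced closed path without locks has a nontrivial label by the first paragraph. One with locks has a nontrivial label by Lemma~\ref{lem:taut}.
\end{proof}

Thus $H$ is free, and we fix a basis $h_1,\ldots,h_d$. By (T2), a closed path crosses an even total number of $x$-edges and $y$-edges. Hence each $h_i$ is a word in $a,b,x,y$ in which the total number of letters $x^{\pm1}$ and $y^{\pm1}$ is even.

\section{The obstruction to freeness}\label{sec:obstruction}

Define a graph $\widetilde\Gamma$ over $\Gamma$ with vertices $(u,i,j)$, where $u$ is a vertex of $\Gamma$ and $(i,j)\in\Z^2$. An edge of $\Gamma$ from $u$ to $u'$ has the following lifts.
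\begin{itemize}
\item If its label is $a^{-r}b^s$, it lifts to an edge from $(u,i,j)$ to $(u',i-r,j+s)$, for all $i,j$.
\item If its label is $x$, it lifts to an edge from $(u,0,j)$ to $(u',0,j)$, for all $j$.
\item If its label is $y$, it lifts to an edge from $(u,i,0)$ to $(u',i,0)$, for all $i$.
\end{itemize}
The projection $\widetilde\Gamma\to\Gamma$ is locally injective, so it is injective on fundamental groups. For $m\geq1$, put $v_m=(v,m,0)$ and
\[
 I_m=a^mHa^{-m}\cap\Theta.
\]

\begin{lemma}\label{lem:lifting}
Let $\gamma$ be a reduced closed path at $v$. Then $a^m\lambda(\gamma)a^{-m}\in\Theta$ if and only if $\gamma$ lifts to a closed path at $v_m$. Consequently $I_m\cong\pi_1(\widetilde\Gamma,v_m)$.
\end{lemma}

\begin{proof}
Write $\lambda(\gamma)=z_0t_1z_1\cdots t_nz_n$, and put $g=a^m\lambda(\gamma)a^{-m}$ and $u_l=a^mz_0\cdots z_l$. Try to lift $\gamma$ starting from $v_m$. Paths in transfer cycles always lift. If the first $l$ locks have been crossed, then after the part labeled $z_l$ the two integer coordinates are the exponents of $a$ and $b$ in $u_l$. So the next lock can be crossed exactly when $u_l\in D_{t_{l+1}}$, and in that case $u_l$ commutes with $t_{l+1}$.

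Suppose that the lift stops at the lock $t_{l+1}$. Commuting across the earlier locks gives
\[
 g=t_1\cdots t_l\cdot\bigl(u_l\,t_{l+1}z_{l+1}\cdots t_n(z_na^{-m})\bigr).
\]
The word in the outer parentheses is taut by Lemma~\ref{lem:free}, and $u_l\notin D_{t_{l+1}}$. By Lemma~\ref{lem:taut} it does not represent an element of $\Theta$. Hence $g\notin\Theta$.

If the whole path lifts, then $g=t_1\cdots t_n\cdot u_na^{-m}$. Since $\Theta\cap D=1$, we have $g\in\Theta$ exactly when $u_n=a^m$, that is, when the lift ends at $v_m$. The last assertion follows because $\lambda$ is injective.
\end{proof}

\begin{lemma}\label{lem:cycle}
The group $I_m$ is infinite cyclic if $m\in S$, and trivial if $m\notin S$.
\end{lemma}

\begin{proof}
By (T1), the preimage of a transfer cycle in $\widetilde\Gamma$ is a disjoint union of bi-infinite lines, and both integer coordinates are strictly monotone along each line. Thus a line has at most one vertex with $i=0$ and at most one with $j=0$. By (T3), it meets at most one $x$-edge and at most one $y$-edge.

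Collapse every line to a point. This does not change the fundamental group. By (T2), each vertex of the collapsed graph has at most one incoming edge and at most one outgoing edge. Therefore each component is either a directed cycle or a directed path, possibly infinite.

It remains to follow the component of $v_m$ forward. For a position $(e,n)$, let $\varepsilon(e,n)$ be the lift of the $y$-edge of $e$ with coordinates $(n,0)$. In particular, $\varepsilon(e_*,m)$ ends at $v_m$. The edge $\varepsilon(e,n)$ ends on a line above a work cycle. This line has a vertex with $i=0$ exactly when the forward walk reads the total amount $n$, and the coordinates there are $(0,n')$, where $n'$ is the amount written. An $x$-edge leaves this vertex exactly when a link $e'$ starts below it. That edge leads to a line above the return loop of $e'$. Along this line $i+j=n'$, so its outgoing edge is $\varepsilon(e',n')$.

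Thus moving forward in the collapsed graph is the same as passing to successive positions. The component of $v_m$ is a cycle exactly when $(e_*,m)$ is periodic, and Lemma~\ref{lem:lifting} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $S$ is $\Sigma^0_1$-complete by Lemma~\ref{lem:simulation}. Put $K=a^mHa^{-m}$, so that $a^mG_ma^{-m}=\langle K,c\rangle$. Lemma~\ref{lem:amalgam} identifies this group with $K*_{I_m}(I_m\times\langle c\rangle)$.

If $m\in S$, then by Lemma~\ref{lem:cycle} the group $I_m$ is generated by $a^mwa^{-m}$ for some nontrivial $w\in H$. Conjugating back gives the stated presentation, and $\langle w,c_m\rangle\cong\Z^2$. If $m\notin S$, then $I_m=1$ and $G_m=H*\langle c_m\rangle$, which is free on $h_1,\ldots,h_d,c_m$.
\end{proof}

\section{Consequences for groups and computability}\label{sec:consequences}

Let $\Pi_0$ be the pentagon product in which $A=\langle a_1,a_2\rangle$, $B=\langle b_1,b_2\rangle$ and $C=\langle c',c''\rangle$ are infinite dihedral groups, each generated by two involutions, while $X=\langle x\rangle$ and $Y=\langle y\rangle$ have order two. We mark it by $a=a_1a_2$, $b=b_1b_2$, $c=c'c''$, $x$ and $y$. It is a right-angled Coxeter group on eight generators.

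\begin{proposition}\label{prop:six}
There is an embedding $\Pi_0\to\GL_6(\Z)$ under which the eight generators have determinant $-1$ and $a$ is unipotent.
\end{proposition}

\begin{proof}
Order the generators as $a_1,a_2,b_1,b_2,x,y,c',c''$, and let
\[
\beta=\left(\begin{array}{rrrrrrrr}
 1&-1& 0& 0&-1& 0&-1&-3\\
-1& 1& 0& 0&-1& 0&-3&-1\\
 0& 0& 1&-1& 0&-1&-2&-2\\
 0& 0&-1& 1& 0&-1&-2&-2\\
-1&-1& 0& 0& 1&-1& 0& 0\\
 0& 0&-1&-1&-1& 1& 0& 0\\
-1&-3&-2&-2& 0& 0& 1&-1\\
-3&-1&-2&-2& 0& 0&-1& 1
\end{array}\right).
\]
The zero entries are exactly the pairs of generators required to commute. By Theorem~\ref{thm:tits}, $\Pi_0$ acts faithfully on $\Z^8$. The matrix $\beta$ annihilates the vectors
\[
 \delta_1=(-1,1,0,0,0,0,1,-1),\qquad\delta_2=(0,0,0,0,-4,-4,1,1),
\]
so $\Pi_0$ fixes $R=\Z\delta_1+\Z\delta_2$ pointwise. The quotient $\Z^8/R$ is free abelian of rank six, because $\delta_1$ and $\delta_2$ can be used to eliminate $\mathbf e_2$ and $\mathbf e_8$. Each generator acts on it with determinant $-1$.

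We check that the action on the quotient is faithful. Every nonzero vector $\mu_1\delta_1+\mu_2\delta_2$ has both a positive and a negative coordinate: consider the first two coordinates if $\mu_1\neq0$, and the fifth and seventh otherwise. Suppose that $w\neq1$ acts trivially on $\Z^8/R$. Then $w\mathbf e_i=\mathbf e_i+\delta$ for some $i$ and some nonzero $\delta\in R$, and hence $w^n\mathbf e_i=\mathbf e_i+n\delta$. For large $n$ this vector has coordinates of both signs, contradicting Theorem~\ref{thm:tits}.

Finally, $a-1$ maps $\Z^8$ into $\langle\mathbf e_1,\mathbf e_2\rangle$. Both $a_1$ and $a_2$ fix $\mathbf e_1+\mathbf e_2$ and act as $-1$ on $\langle\mathbf e_1,\mathbf e_2\rangle/\langle\mathbf e_1+\mathbf e_2\rangle$. Hence $(a-1)^3=0$.
\end{proof}

\begin{theorem}\label{thm:matrices}
There are matrices $h_1,\ldots,h_d\in\SL_6(\Z)$ and $c_m\in\SL_6(\Z)$, $m\geq1$, with the entries of $c_m$ polynomial in $m$, such that $h_1,\ldots,h_d,c_m$ generate a group containing $\Z^2$ if $m\in S$, and are a free basis if $m\notin S$.
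\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\Pi_0$, and then Proposition~\ref{prop:six}. The elements $a,b,c$ have determinant $1$. So do the $h_i$, since each is a word with an even number of letters $x$ and $y$. As $a$ is unipotent, the entries of $a^{\pm m}$, and hence those of $c_m$, are polynomials in $m$.
\end{proof}

We can reduce the number of matrices to two by inducing this representation.

\begin{theorem}\label{thm:two}
With the matrices of Theorem~\ref{thm:matrices}, define block matrices in $\SL_{6d}(\Z)$ by
\[
 U=\begin{pmatrix}h_1&&&\\&h_2&&\\&&\ddots&\\&&&h_d\end{pmatrix},\qquad
 V_m=\begin{pmatrix}0&&&c_m\\1&0&&\\&\ddots&\ddots&\\&&1&0\end{pmatrix}.
\]
If $m\in S$, then $\langle U,V_m\rangle$ is not free. If $m\notin S$, it is free of rank two.
\end{theorem}

\begin{proof}
The blocks have even size, so $\det V_m=1$. Let $F$ be free on $s,t$, and let $F'$ be the kernel of the map $F\to\Z/d\Z$ with $s\mapsto1$ and $t\mapsto0$. It has the basis consisting of $s^d$ and the elements $s^{-j}ts^j$, $0\leq j<d$. Define $\rho:F'\to\SL_6(\Z)$ by $\rho(s^d)=c_m$ and $\rho(s^{-j}ts^j)=h_{j+1}$. The induced representation of $F$ sends $t$ to $U$ and $s$ to $V_m$, and its kernel is
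\[
 \bigcap_{j=0}^{d-1}s^j(\ker\rho)s^{-j}.
\]
If $m\notin S$, this kernel is trivial.

Let $m\in S$. The kernel is then an intersection of finitely many nontrivial normal subgroups of $F'$. Such an intersection is nontrivial, since two nontrivial normal subgroups with trivial intersection would commute and give a copy of $\Z^2$ in a free group. So $U,V_m$ satisfy a relation. As $F$ is Hopfian, $\langle U,V_m\rangle$ could be free only by being cyclic. This is impossible, because the image of $F'$ in it maps onto $G_m$, which contains $\Z^2$.
\end{proof}

For surfaces we use a theorem of Koberda \cite[Theorem 1.1]{Koberda}. Given finitely many pairwise nonisotopic essential simple closed curves on a hyperbolic surface of finite type, all sufficiently high powers of the Dehn twists about them generate the right-angled Artin group in which two generators commute exactly when the curves can be made disjoint.

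\begin{lemma}\label{lem:contain}
Each group in items (2) and (3) of Corollary~\ref{cor:intro} contains $A(C_5)$.
\end{lemma}

\begin{proof}
Place five punctures on the equator of a sphere, and take the five curves that surround two consecutive punctures. Their disjointness graph is a pentagon. The curve graph of the twice-punctured torus is isomorphic to that of the five-punctured sphere \cite{Luo}, so it also contains an induced pentagon. Every surface with $3g-3+p\geq2$ has an essential subsurface of one of these two types, and Koberda's theorem applies.

The quotient of $B_4$ by its center is the group of mapping classes of the five-punctured sphere that fix a chosen puncture. It contains the five twists. Their lifts to twists of the punctured disc satisfy the same commutation relations, so $A(C_5)$ embeds in $B_4$, and hence in $B_n$ for $n\geq4$. The quotient also embeds in $\Aut(F_2)$ \cite{DFG}, which embeds in $\Aut(F_n)$ for $n\geq2$ and in $\Out(F_n)$ for $n\geq3$.
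\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
Let $G$ be one of the listed groups. By Theorem~\ref{thm:matrices}, or by Theorem~\ref{thm:main} and Lemma~\ref{lem:contain}, we can compute from $m$ a tuple that lies outside $\Fr_3(G)$ if $m\in S$, and in $\Fr_1(G)$ if $m\notin S$. So the complement of $S$ many-one reduces to each $\Fr_i(G)$. The word problem of $G$ is decidable, so the existence of a relation is recursively enumerable and $\Fr_1(G)$ is $\Pi^0_1$. The statement on two matrices is Theorem~\ref{thm:two}, with $N=6d$.
\end{proof}

The proof also gives an undecidability result that does not involve $c$. When $A,B,X,Y$ are infinite cyclic, $P$ is the right-angled Artin group $A(P_4)$ of the path with four vertices, in which subgroup membership is decidable \cite{KWM}.

\begin{corollary}
It is undecidable whether two finitely generated subgroups of $A(P_4)$ have trivial intersection, even if both are free and their intersection is known to be trivial or infinite cyclic.
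\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:cycle} to $a^mHa^{-m}$ and $\Theta=\langle x,y\rangle$. The first is free by Lemma~\ref{lem:free}, and the second by Lemma~\ref{lem:taut}.
\end{proof}

\begin{remark}
Every $G_m$ is free or a one-relator group. Thus the freeness problem in $\SL_6(\Z)$ stays undecidable under the promise that the subgroup is finitely presented.
\end{remark}

\begin{remark}\label{rem:product}
No such construction exists inside $F_2\times F_2$. As in the proof of Theorem~\ref{thm:two}, a homomorphism from a nonabelian free group to a direct product of two groups is injective exactly when one of its coordinates is. For maps between free groups, injectivity can be decided by Nielsen reduction.
\end{remark}

Freeness is decidable in $\SL_2(\Z)$, which is virtually free. This leaves three dimensions over the integers.

\begin{question}
Is the freeness problem decidable in $\SL_n(\Z)$ for $n=3,4,5$? Is it decidable in $\SL_2(\Q)$?
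\end{question}

The dimension in Theorem~\ref{thm:two} depends on the size of a universal machine, and we have not tried to make it small.

\begin{question}
What is the least $N$ for which it is undecidable whether two matrices in $\SL_N(\Z)$ generate a free group?
\end{question}

\end{document}
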